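\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\vac}{\mathbf 1}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\hV}{\widehat V}
\newcommand{\hR}{\widehat R}
\newcommand{\hG}{\widehat G}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Specm}{Specm}
\DeclareMathOperator{\Var}{Var}
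\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[Zhu algebras and associated varieties]{\bf Zhu algebras and associated varieties of quasi-lisse and affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Zhu algebra $A(V)$ governs the positive energy representations of a vertex operator algebra $V$, while nonzero points of the associated variety $X_V$ give smooth modules outside this class. Arakawa conjectured that $X_V$ is nevertheless the variety of the graded algebra $\gr A(V)$. We prove this conjecture for all quasi-lisse vertex operator algebras, and for all quotients of universal affine vertex algebras, in every type and at every noncritical level. The proofs use a true height filtration attached to a point of $X_V$.
\vskip.3cm
\noindent{\bf Keywords:} Vertex algebras, Zhu algebras, associated varieties, affine Kac-Moody algebras, smooth modules

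\noindent{\bf Mathematics Subject Classification} 2020: 17B69, 17B67, 17B35, 17B63.
\end{abstract}

\maketitle

\section{Introduction}

Two algebras introduced by Zhu \cite{Z} underlie much of the representation theory of a vertex operator algebra $V$. One is the associative algebra $A(V)$, whose irreducible modules correspond to the irreducible positive energy $V$-modules. The other is the Poisson algebra $R_V=V/C_2(V)$. Its maximal spectrum $X_V$ is the associated variety of $V$ \cite{A1}. For vertex algebras coming from four-dimensional superconformal field theories, $X_V$ is expected to be the Higgs branch \cite{BR}.

The algebra $A(V)$ is filtered, and there is a surjection $R_V\to\gr A(V)$ \cite{DK,ALY}. It gives an inclusion
$$Z_V:=\Specm\gr A(V)\subseteq X_V.$$
The surjection is bijective for integrable affine vertex algebras of type $A$ \cite{FFL}, but not for $E_8$ at level one \cite{GG}. Arakawa \cite{A3} conjectured that the discrepancy is always nilpotent: \emph{$Z_V=X_V$ for every simple, finitely strongly generated vertex operator algebra of CFT type.}

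Arakawa proved the conjecture for the simple affine vertex algebras $L_k(\g)$ at admissible levels \cite{A3}. For $L_{-1}(\mathfrak{sl}_n)$, $n\geq4$, and $L_{-m}(\mathfrak{sl}_{2m})$, $m\geq2$, it follows from the work of Arakawa and Moreau \cite{AM}. These proofs rest on an explicit knowledge of $X_V$.

For general $k$ the variety of $L_k(\g)$ is not known. Shan, Yan and Zhao \cite{SYZ} proposed a description in the simply-laced types. Adamovi\'c, Dai and Sun \cite{ADS} recently found all noncritical levels at which it lies in the nilpotent cone, and computed it at these levels in rank at most six and in types $E_7$, $E_8$.

A vertex algebra is called quasi-lisse if $X_V$ has finitely many symplectic leaves. Arakawa and Kawasetsu \cite{AK} showed that it then has finitely many irreducible ordinary modules, whose characters satisfy modular differential equations. Modular invariance was studied further in \cite{AEL}.

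The inclusion $Z_V\subseteq X_V$ bounds the supply of positive energy modules from above, and this is how it is used in \cite{AK}. The opposite inclusion asserts that enough such modules exist. To our knowledge it has remained open both for quasi-lisse and for affine vertex algebras. We prove it for these two classes, without computing either variety (cf. Theorem \ref{main} and Theorem \ref{affine}).

\begin{thm}\label{A}
Let $V$ be a finitely strongly generated $\Z_+$-graded vertex operator algebra. Then $Z_V$ contains every irreducible component of $X_V$ on which the Poisson bracket is generically nondegenerate. In particular, $Z_V=X_V$ if $V$ is quasi-lisse.
\end{thm}

\begin{thm}\label{B}
Let $\g$ be a simple finite-dimensional Lie algebra and $k\neq-h^\vee$. Then $Z_V=X_V$ for every quotient $V$ of the universal affine vertex algebra $V^k(\g)$. In particular, this holds for $V=L_k(\g)$.
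\end{thm}

Neither theorem assumes that $V$ is simple. It follows that the associated variety of an affine vertex algebra is determined by the list of its irreducible highest weight modules (cf. Corollary \ref{hw}). We also obtain the equality for Drinfeld-Sokolov reductions (cf. Corollary \ref{DS}). We do not prove the conjecture for arbitrary $V$: outside these cases, our method does not reach components on which the bracket is everywhere degenerate.

Our starting point is an idea of Futorny, Guo, Xue and Zhao \cite{FGXZ}. They study smooth $\widehat{\mathfrak{sl}}_2$-modules induced from a character which is nonzero on a top mode, and they control these modules by the \emph{true height}, which measures each mode by its distance from the top one. A point $x\in X_V$ is such a character for an arbitrary vertex algebra, and we attach to it a true height filtration of $V$. If $x$ is a symplectic point, the completion of $V$ has a new grading, which produces a vertex algebra $W$. If $x$ were not in $Z_V$, a twisted Zhu algebra of $W$ would vanish, and we exclude this by means of trace functions. In the affine case the same filtration reduces the non-nilpotent points to Levi subalgebras.

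Several other ideas are borrowed. The passage from $V$ to $W$ is modelled on the local study of symplectic singularities by Kaledin \cite{Ka} and on the free field realizations of Beem, Meneghelli and Rastelli \cite{BMR}. The argument with traces adapts the proof of existence of twisted modules by Dong, Li and Mason \cite{DLM}. Our use of Wakimoto realizations is closest to \cite{ADS}, which treats the simple quotient and the centers of maximal Levi subalgebras.

The ground field is $\C$. We write $\Z_+$ and $\N$ for the sets of nonnegative and positive integers. The vacuum vector and the translation operator of a vertex algebra are denoted by $\vac$ and $T$.

\section{Vertex algebras and Zhu algebras}

\subsection{Associated varieties}
Let $V$ be a vertex algebra with vertex operators $Y(a,z)=\sum_{n\in\Z}a_{(n)}z^{-n-1}$. For $g\in\C((z))$ put $a_{[g]}b=\Res_z g(z)Y(a,z)b$. We have
\begin{equation}\label{comm}
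(Ta)_{[g]}=-a_{[g']},\qquad [a_{[g]},b_{[h]}]=\sum_{j\geq0}\frac1{j!}(a_{(j)}b)_{[g^{(j)}h]}.
\end{equation}

A {\bf grading} of $V$ is a decomposition $V=\bigoplus_{m\in\frac1d\Z}V_m$, for some $d\in\N$, such that $\vac\in V_0$ and $(V_m)_{(n)}V_{m'}\subseteq V_{m+m'-n-1}$. We write $\Delta_a$ for the weight of a homogeneous vector $a$, and $v_m$ for the component of $v$ in $V_m$. The spaces $V_{\leq m}$ and $V_{<m}$ have the obvious meaning. We say that $V$ is of {\bf finite type} if it is $\Z_+$-graded and strongly generated by finitely many homogeneous vectors.

Let $C_2(V)$ be the span of all $a_{(-2)}b$. Then $R_V=V/C_2(V)$ is a Poisson algebra with $\bar a\bar b=\overline{a_{(-1)}b}$ and $\{\bar a,\bar b\}=\overline{a_{(0)}b}$. For $V$ of finite type set $X_V=\Specm R_V$, regarded as a reduced variety. A point $x\in X_V$ has a maximal ideal $\m_x\subset R_V$ and defines a functional $\lambda_x(v)=\bar v(x)$ on $V$. If $V$ is quasi-lisse, every irreducible component of $X_V$ is the closure of a symplectic leaf \cite[Section 2]{AK}.

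We will use the filtration of Li \cite{Li}. Let $\LL^n$ be the span of the vectors $a^1_{(-k_1-1)}\cdots a^s_{(-k_s-1)}\vac$ with $a^i\in V$, $k_i\in\Z_+$ and $\sum k_i\geq n$. Then
\begin{equation}\label{Li}
G=\bigoplus_{n\geq0}G^n,\qquad G^n=\LL^n/\LL^{n+1},
\end{equation}
is a commutative algebra under the $(-1)$-st product, and $T$ induces a derivation $\partial$ of degree one. As a differential algebra, $G$ is generated by $G^0=R_V$.

\subsection{Zhu algebras}
Let $V$ be of finite type. For homogeneous $a$ put
\begin{equation}\label{square}
Y[a,z]=e^{\Delta_az}Y(a,e^z-1).
\end{equation}
The Zhu algebra is $A(V)=V/O(V)$, where $O(V)$ is spanned by the vectors
$$\Res_w\frac{(1+w)^{\Delta_a}}{w^2}Y(a,w)b=\Res_z\frac{e^z}{(e^z-1)^2}Y[a,z]b.$$
It is filtered by the images of the spaces $V_{\leq n}$. The kernel of $R_V\to\gr A(V)$ in degree $n$ consists of the classes of $v_n$ for $v\in O(V)\cap V_{\leq n}$. Therefore
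\begin{equation}\label{ZV}
Z_V=\{x\in X_V\mid\lambda_x(v_n)=0\text{ for all $n$ and all }v\in O(V)\cap V_{\leq n}\}.
\end{equation}
In particular, for a homomorphism $V\to V'$ preserving the gradings, the induced map $X_{V'}\to X_V$ sends $Z_{V'}$ into $Z_V$.

Huang \cite{H} gave a form of this construction which does not refer to the grading. Put
$$\zeta(z)=\pi\cot\pi z,\qquad \wp(z)=-\zeta'(z)=\sum_{n\in\Z}\frac1{(z+n)^2}.$$
For any vertex algebra $W$, let $O^\flat(W)$ be the span of all $a_{[\wp]}b$ with $a,b\in W$. If $W$ is graded and $a,b$ are homogeneous, then
\begin{equation}\label{lead}
a_{[\wp]}b\in a_{(-2)}b+W_{<\Delta_a+\Delta_b+1},\qquad a_{[\zeta]}b\in a_{(-1)}b+W_{<\Delta_a+\Delta_b}.
\end{equation}

\begin{lem}\label{flat}
We have the following.
\begin{itemize}
\item[(1)] For any vertex algebra $W$ and any $a\in W$, the operator $a_{[\zeta]}$ preserves $O^\flat(W)$.
\item[(2)] Let $V$ be a vertex operator algebra of finite type and $v\in O(V)\cap V_{\leq n}$. Then there is $v'\in O^\flat(V)\cap V_{\leq n}$ with $v'_n=v_n$.
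\end{itemize}
\end{lem}

\begin{proof}
(1) Since $\wp=\zeta^2+\pi^2$, the derivatives $\wp^{(j)}$, $j\geq0$, span $\wp\,\C[\zeta]$. By the first formula in \eqref{comm}, $b_{[h]}W\subseteq O^\flat(W)$ for all $h\in\wp\,\C[\zeta]$. Now apply the second formula to $[a_{[\zeta]},b_{[\wp]}]$, noting that $\zeta^{(j)}\wp\in\wp\,\C[\zeta]$.

(2) By Zhu's change of variable theorem (\cite[Section 4.2]{Z}, see also \cite{H}), there is an operator $\mathcal R=\exp(\sum_{j\geq1}c_jL_j)$, $c_j\in\C$, with $\mathcal R\,Y[a,z]b=Y(\mathcal Ra,z)\mathcal Rb$. Hence $\mathcal Rv$ is a sum of vectors $a_{[g]}b$ with $g=e^z/(e^z-1)^2$. Since $\wp(z)=(2\pi i)^2g(2\pi iz)$, we may take $v'=(2\pi i)^{n-L_0}\mathcal Rv$.
\end{proof}

The conformal vector is used in Theorem \ref{A} only through part (2). The next example shows that $Z_V=X_V$ can fail without a conformal vector, so that the critical level must be excluded from Theorem \ref{B}.

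\begin{exa}\label{critical}
Let $S\in V^{-2}(\mathfrak{sl}_2)$ be the Segal-Sugawara vector, which is central of weight $2$. The ideal generated by $TS$ lies in $C_2(V^{-2}(\mathfrak{sl}_2))$. Hence the quotient $V$ by this ideal has $X_V=\mathfrak{sl}_2^*$. On the other hand, $O(V)$ contains $TS+2S=2S$. So $Z_V$ lies in the nilpotent cone.
\end{exa}

\subsection{True height}
Let $V$ be of finite type with homogeneous strong generators $u^1,\dots,u^N$. Fix $x\in X_V$ and put $\hat u^i=u^i-\lambda_x(u^i)\vac$. A {\bf word} is an operator
$$P=\hat u^{i_1}_{(-k_1-1)}\cdots\hat u^{i_s}_{(-k_s-1)},\qquad s\in\Z_+,\ k_j\in\Z.$$
Its {\bf length} is $\sum_j\Delta_{u^{i_j}}$ and its {\bf true height} is $\sum_j(k_j+\frac12)$. If all $k_j\geq0$, we call $P\vac$ a {\bf monomial}. For $p\in\frac12\Z$, let $F^p=F^pV$ be the span of the monomials of true height at least $p$.

Clearly $F^p=V$ for $p\leq0$, and each $V/F^p$ is finite-dimensional. We have $F^{1/2}=\ker\lambda_x$. For $p\geq0$ the image of $F^p$ in $R_V$ is $\m_x^{2p}$.

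\begin{rem}
Let $V=V^k(\mathfrak{sl}_2)$, and let $x$ vanish on $e$ and $f$ but not on $h$. In the dual module $V^*$, the vector $\lambda_x$ is annihilated by $e(n)$, $f(n)$, $h(n+1)$ for $n\geq1$ and by $h(0)$. It is an eigenvector of $h(1)$ with nonzero eigenvalue. So it generates a quotient of a module $\widehat M(\varphi_{0,0})$ of \cite{FGXZ}. The numbers $k_j$ are the distances from the top mode used there. We add $\frac12$ for each factor in order to make $V/F^p$ finite-dimensional.
\end{rem}

\begin{lem}\label{height}
For all $p,p'\in\frac12\Z$ and $n\in\Z$ we have $(F^p)_{(n)}F^{p'}\subseteq F^{p+p'-n-1}$.
\end{lem}

\begin{proof}
Let $v$ be a monomial of true height $p$ and length $\ell$. Then $Y(v,z)$ is a normally ordered product of derivatives of the fields $Y(\hat u^i,z)$. Hence $v_{(-m-1)}$ acts on each vector as a finite linear combination of words of true height $p+m$ and length $\ell$. So it suffices to show that $P\vac\in F^p$ for every word $P$ of true height $p$.

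We use induction on the length of $P$. We have
$$[\hat u^i_{(-k-1)},\hat u^j_{(-l-1)}]=\sum_{n\geq0}\binom{-k-1}{n}(u^i_{(n)}u^j)_{(-k-l-n-2)}.$$
The vector $u^i_{(n)}u^j$ is a combination of monomials of length less than $\Delta_{u^i}+\Delta_{u^j}$. By the first paragraph, the commutator acts as a combination of words of smaller length and of true height at least $k+l+1=(k+\frac12)+(l+\frac12)$.

If $P\vac$ is not a monomial, move a factor with $k_j<0$ to the right end, where it annihilates $\vac$. All commutator terms lie in $F^p$ by the induction hypothesis.
\end{proof}

In particular, $\LL^n\subseteq F^n$. Moreover, all $n$-th products extend by continuity to the completion $\hV=\varprojlim V/F^p$.

\section{Symplectic components}

{\bf In this section $V$ is a vertex operator algebra of finite type, and $x$ is a smooth point of $X_V$ at which the Poisson bracket is nondegenerate.} Write $R=R_V$ and $\m=\m_x$, and let $\hR$ be the $\m$-adic completion of $R$. The algebra $\hR$ may have nilpotent elements.

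\subsection{A grading centered at $x$}
The operator $L_0$ moves the point $x$ in general, and then it does not preserve the true height filtration. We correct it by a zero mode.

\begin{lem}\label{D}
There is $f\in V$ such that $D=L_0-f_{(0)}$ preserves every $F^p$ and acts as the scalar $\frac12$ on the cotangent space $T_x^*X_V$.
\end{lem}

\begin{proof}
For any $f$, the operator $f_{(0)}$ is a derivation of all $n$-th products. Hence $D\vac=0$ and
\begin{equation}\label{Leibniz}
D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b.
\end{equation}
So $D$ induces the derivation $E-\{\bar f,\cdot\}$ of $R$, where $E$ is induced by $L_0$.

Choose formal Darboux coordinates $\xi_1,\dots,\xi_r$ on $X_V$ at $x$, and put $E_0=\frac12\sum\xi_i\,\partial/\partial\xi_i$. Both $\delta=E$ and $\delta=E_0$ satisfy
$$\delta\{a,b\}=\{\delta a,b\}+\{a,\delta b\}-\{a,b\}.$$
Thus $E-E_0$ is a symplectic vector field. By the formal Poincar\'e lemma it equals $\{\hat f,\cdot\}$ for some $\hat f\in\C[[\xi_1,\dots,\xi_r]]$. Choose $f\in V$ such that $\bar f$ and $\hat f$ agree modulo terms of degree at least three. Then $E-\{\bar f,\cdot\}$ vanishes at $x$ and has linear part $E_0$.

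In particular, $DV\subseteq\ker\lambda_x=F^{1/2}$. Applying \eqref{Leibniz} to a monomial and using Lemma \ref{height}, we get $DF^p\subseteq F^p$.
\end{proof}

Fix such a $D$. Its eigenvalues need not be rational, so we also fix a $\Q$-linear map $\varrho:\C\to\Q$ with $\varrho(1)=1$. If $D$ acts on a finite-dimensional space $B$, let $B^{[m]}$ be the sum of the generalized eigenspaces whose eigenvalues $\mu$ satisfy $\varrho(\mu)=m$. We say that its elements have {\bf local weight} $m$.

The functor $B\mapsto B^{[m]}$ is exact. Passing to inverse limits, we obtain
$$\hV=\prod_{m\in\Q}\hV^{[m]},\qquad \hR=\prod_{m\in\Q}\hR^{[m]},$$
and every closed $D$-stable subspace decomposes in the same way. Set $W_m=\hV^{[m]}$ and $W=\bigoplus_mW_m$. For $v\in V$, denote by $v^{[m]}$ the component of its image in $W_m$. We have $0\neq\vac\in W_0$, and \eqref{Leibniz} gives
\begin{equation}\label{Wgr}
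(W_m)_{(n)}W_{m'}\subseteq W_{m+m'-n-1}.
\end{equation}

The nilradical $\mathfrak n$ of $R$ is stable under derivations. So $\mathfrak n\hR$ is a closed, nilpotent, $D$-stable ideal, and $T^*_xX_V=\m\hR/(\m^2\hR+\mathfrak n\hR)$. We can therefore choose generators
$$\eta_1,\dots,\eta_r,\ \nu_1,\dots,\nu_s$$
of the ideal $\m\hR$ such that each $\eta_i$ has local weight $\frac12$, and each $\nu_j$ is nilpotent and homogeneous for the local weight. The local weights of the $\nu_j$ may be negative. Let $d$ be an even common denominator for them.

\begin{lem}\label{finite}
We have $W_m=0$ unless $m\in\frac1d\Z$, and $\dim W_{\leq M}<\infty$ for every $M$.
\end{lem}

\begin{proof}
By \eqref{Leibniz}, $D$ preserves the Li filtration. It acts on the algebra $G$ in \eqref{Li} as a derivation with $[D,\partial]=\partial$. Each $G^n$ is a finitely generated $R$-module. Let $\hG^n$ be its $\m$-adic completion. Since $\partial(\m^{j+1}G^n)\subseteq\m^jG^{n+1}$, the sum $\hG=\bigoplus_n\hG^n$ is again a commutative differential algebra. Every quotient $G^n/\m^jG^n$ is spanned by the images of products of the elements
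\begin{equation}\label{vars}
\partial^k\eta_i,\quad\partial^k\nu_l\in\hG\qquad(k\in\Z_+)
\end{equation}
having $n$ derivatives in total.

The elements \eqref{vars} have local weights in $\frac1d\Z$, and only finitely many of them lie below any given bound. All $\partial^k\eta_i$ have positive local weight. All $\partial^k\nu_l$ are nilpotent, because the nilradical of $\hG$ is stable under $\partial$. Hence the number $C(M)$ of nonzero products of the elements \eqref{vars} with local weight at most $M$ is finite.

The Li filtration induces a finite $D$-stable filtration of $V/F^p$. By Lemma \ref{height}, its $n$-th subquotient is a quotient of $G^n/\m^{2p}G^n$. So all local weights of $V/F^p$ lie in $\frac1d\Z$, and
$$\sum_{m\leq M}\dim(V/F^p)^{[m]}\leq C(M).$$
This bound does not depend on $p$, which proves the lemma.
\end{proof}

In particular, the local weights are bounded below. So for $a,b\in V$ we have a finite sum
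\begin{equation}\label{components}
(a_{(n)}b)^{[m]}=\sum_{m'+m''-n-1=m}(a^{[m']})_{(n)}b^{[m'']}.
\end{equation}

\begin{prop}\label{W}
The space $W$ is a graded vertex algebra, and $R_W$ is naturally identified with the subalgebra of $\hR$ generated by the $\eta_i$ and the $\nu_j$. Moreover:
\begin{itemize}
\item[(1)] the quotient of $R_W$ by the ideal generated by $(R_W)_{1/2}$ is finite-dimensional;
\item[(2)] if $v\in V$ and $\lambda_x(v)\neq0$, then the class of $v^{[0]}$ is invertible in $(R_W)_0$.
\end{itemize}
\end{prop}

\begin{proof}
For $a,b\in W$ we have $a_{(n)}b=0$ for large $n$, by \eqref{Wgr} and Lemma \ref{finite}. The vacuum axioms hold by continuity. Consider the Borcherds identity
\begin{multline*}
\sum_{j\geq0}\binom mj(a_{(l+j)}b)_{(m+n-j)}c\\
=\sum_{j\geq0}(-1)^j\binom lj\big(a_{(m+l-j)}b_{(n+j)}c-(-1)^lb_{(n+l-j)}a_{(m+j)}c\big).
\end{multline*}
By Lemma \ref{height}, its terms with index $j$ lie in $F^{j-|l|-|m|-|n|-1}$ for all $a,b,c\in V$. Modulo a given $F^p$, both sides are therefore finite sums whose range does not depend on $a,b,c$. So the identity extends to $\hV$ by continuity, and $W$ is a vertex algebra.

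The natural map $\hV\to\hR$ sends $W_m$ onto $\hR^{[m]}$, and it annihilates $C_2(W)$ by continuity. For large $p$ we have $W_m=(V/F^p)^{[m]}$ and $\hR^{[m]}=(R/\m^{2p})^{[m]}$. Hence the kernel in $W_m$ is spanned by the vectors $(a_{(-2)}b)^{[m]}$ with $a,b\in V$. These lie in $C_2(W)$ by \eqref{components}. Thus $R_W=\bigoplus_m\hR^{[m]}$. Each $\hR^{[m]}$ is finite-dimensional, so it is spanned by products of the $\eta_i$ and the $\nu_j$.

Statement (1) follows because the $\nu_j$ are nilpotent. A nonconstant product of local weight zero must involve some $\nu_j$. So the class of $v^{[0]}$ is $\lambda_x(v)$ plus a nilpotent element, which proves (2).
\end{proof}

\subsection{Trace functions}
We now show that $O^\flat(W)\neq W$. We will use only the grading of $W$, Lemma \ref{finite} and Proposition \ref{W}(1). In this subsection, $\Delta_a$ and $Y[a,z]$ refer to this grading.

For a linear map $A:W\to\prod_mW_m$, with diagonal blocks $A_m:W_m\to W_m$, put
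$$\Tr A=\sum_m\operatorname{tr}(A_m)\,q^m\in\C((q^{1/d})).$$
For $b\in W$ set $Y(b,1)=\sum_nb_{(n)}$ and $\chi(b)=\Tr Y(b,1)$. Extend $\chi$ linearly over $\C((q^{1/d}))$. Note that
\begin{equation}\label{char}
\chi(\vac)=\sum_m(\dim W_m)\,q^m\neq0.
\end{equation}

Let $\Delta\in\frac1d\Z$. Call a function $\psi(z)$ {\bf $\Delta$-admissible} if it tends to zero as $\operatorname{Re}z\to\pm\infty$ and
$$e^{(\Delta-1)z}\psi(z)=\Psi(e^z)\quad\text{for some }\Psi\in\C[w^{\pm1},(w-1)^{-1}].$$
Then $\psi=\sum_{\kappa<0}c_\kappa e^{\kappa z}$ for $\operatorname{Re}z>0$, and $\psi=\sum_{\kappa>0}c_\kappa e^{\kappa z}$ for $\operatorname{Re}z<0$. Here $\kappa$ runs over $-\Delta+\Z$, and the $c_\kappa$ grow at most polynomially. Define
$$\psi_q(z)=\psi(z)+\sum_{\kappa\neq0}c_\kappa\frac{q^{|\kappa|}}{1-q^{|\kappa|}}\,e^{\kappa z}.$$
The Laurent coefficients of $\psi_q$ at $z=0$ are power series in $q^{1/d}$ which converge in the unit disc. Summing the geometric series, we find that near $z=0$
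\begin{equation}\label{period}
\psi_q(z)=\sum_{n\in\Z}\psi(z+nt)\qquad\text{for }q^{1/d}=e^{-t/d},\ t>0.
\end{equation}

The next lemma is a form of the recursion relations of \cite{Z,DLM}. We include a proof, since our grading is fractional and need not come from a conformal vector.

\begin{lem}\label{recursion}
If $a\in W_\Delta$, $b\in W$ and $\psi$ is $\Delta$-admissible, then
$$\chi\big(\Res_z\psi_q(z)Y[a,z]b\big)=0.$$
\end{lem}

\begin{proof}
Put $a_\kappa=a_{(\kappa+\Delta-1)}$, an operator of degree $-\kappa$. The substitution $1+w=e^z$ gives $\Res_z\psi(z)Y[a,z]b=\Res_w\Psi(1+w)Y(a,w)b$. So the Borcherds identity yields
\begin{align}
Y\big(\Res_z\psi(z)Y[a,z]b,1\big)&=\sum_{\kappa<0}c_\kappa a_\kappa Y(b,1)-\sum_{\kappa>0}c_\kappa Y(b,1)a_\kappa,\label{B1}\\
Y\big(\Res_ze^{\kappa z}Y[a,z]b,1\big)&=a_\kappa Y(b,1)-Y(b,1)a_\kappa.\label{B2}
\end{align}
Each diagonal block of \eqref{B1} is a finite sum, since the weights are bounded below.

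Let $C_\kappa=\chi(\Res_ze^{\kappa z}Y[a,z]b)$. By cyclicity of the trace, $\Tr Y(b,1)a_\kappa=q^\kappa\Tr a_\kappa Y(b,1)$. Together with \eqref{B2} this gives
$$\Tr a_\kappa Y(b,1)=-\frac{q^{|\kappa|}C_\kappa}{1-q^{|\kappa|}}\quad(\kappa<0),\qquad
\Tr Y(b,1)a_\kappa=\frac{q^{\kappa}C_\kappa}{1-q^{\kappa}}\quad(\kappa>0).$$
Now apply $\Tr$ to \eqref{B1}.
\end{proof}

\begin{prop}\label{nonzero}
We have $O^\flat(W)\neq W$.
\end{prop}

\begin{proof}
For $\Delta\in\frac1d\Z$ choose $\alpha\in(0,1]$ with $\alpha+\Delta\in\Z$, and put
$$\psi^\Delta(z)=-\frac d{dz}\,\frac{e^{\alpha z}}{e^z-1},\qquad\varphi(z)=\frac{e^{z/2}}{e^z-1}.$$
Then $\psi^\Delta$ is $\Delta$-admissible and $\varphi$ is $\frac12$-admissible. For homogeneous $a,b\in W$ and $y\in W_{1/2}$ consider
$$r(a,b)=\Res_z\psi^{\Delta_a}_q(z)Y[a,z]b,\qquad s(y,b)=\Res_z\varphi_q(z)Y[y,z]b.$$
These are vectors in $W_{\leq\Delta_a+\Delta_b+1}$ and $W_{\leq\Delta_b+1/2}$ respectively, with convergent power series in $q^{1/d}$ as coefficients. By Lemma \ref{recursion}, $\chi$ vanishes on them.

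We first compute their limits for $q=e^{-t}$, $t\to0+$. We have $z^2\psi^\Delta(z)\to1$ as $z\to0$, and $z^2\psi^\Delta(z)$ is bounded on the strip $|\operatorname{Im}z|\leq1$. By \eqref{period} and dominated convergence,
$$t^2\psi_q^\Delta(tz)=\sum_{n\in\Z}t^2\psi^\Delta(t(z+n))\longrightarrow\wp(z)$$
uniformly on the circle $|z|=\frac12$. Hence the Laurent coefficients at $z=0$ converge. Since $\varphi_q$ is odd and $\varphi_q'=-\psi_q^{1/2}$, the Laurent coefficients of $t\varphi_q(tz)$ converge to those of $\zeta(z)$.

Let $\sigma_t$ act on $W_m$ as $t^{-m}$. Then $\sigma_tY(a,w)b=t^{-\Delta_a-\Delta_b}Y(a,w/t)b$, and so
$$t^{\Delta_a+\Delta_b+1}\sigma_t\,r(a,b)=\Res_zt^2\psi_q^{\Delta_a}(tz)\,e^{\Delta_atz}\,Y\Big(a,\frac{e^{tz}-1}t\Big)b.$$
There is a similar formula for $s(y,b)$. We conclude that
\begin{equation}\label{limits}
t^{\Delta_a+\Delta_b+1}\sigma_t\,r(a,b)\to a_{[\wp]}b,\qquad t^{\Delta_b+1/2}\sigma_t\,s(y,b)\to y_{[\zeta]}b.
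\end{equation}

Now suppose that $O^\flat(W)=W$. For $M\geq0$, let $S_M\subseteq W_{\leq M}$ be the span of the vectors
$$a_{[\wp]}b\quad(\Delta_a+\Delta_b+1\leq M),\qquad y_{[\zeta]}b\quad(y\in W_{1/2},\ \Delta_b+\tfrac12\leq M).$$
By Proposition \ref{W}(1) there is $M_0$ such that, for $m>M_0$, the space $W_m$ is spanned by vectors $a_{(-2)}b$ and $y_{(-1)}b$ with $y\in W_{1/2}$. By \eqref{lead}, $W_m\subseteq S_M+W_{<m}$ for $M_0<m\leq M$. By our assumption, the finite-dimensional space $W_{\leq M_0}$ lies in $S_M$ for large $M$. Fix such an $M$. Then $S_M=W_{\leq M}$.

Choose a basis of $W_{\leq M}$ among the above spanning vectors. Let $\delta$ be the determinant of the corresponding vectors $r(a,b)$ and $s(y,b)$. It is a power series in $q^{1/d}$ which converges in the unit disc. By \eqref{limits}, its value at $q=e^{-t}$ is nonzero for small $t>0$. So $\delta$ is a nonzero series, and these vectors form a basis of $W_{\leq M}\otimes\C((q^{1/d}))$. Hence $\chi(\vac)=0$, which contradicts \eqref{char}.
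\end{proof}

Note that the series $\chi(b)$ were used only formally. Their convergence is not needed.

\subsection{The quasi-lisse case}

\begin{thm}\label{main}
The point $x$ lies in $Z_V$. Consequently, $Z_V$ contains every irreducible component of $X_V$ on which the Poisson bracket is generically nondegenerate. If $V$ is quasi-lisse, then $Z_V=X_V$.
\end{thm}

\begin{proof}
Suppose $x\notin Z_V$. By \eqref{ZV} and Lemma \ref{flat}(2), there are $n\in\Z_+$ and $v\in O^\flat(V)\cap V_{\leq n}$ with $\lambda_x(v_n)\neq0$. Define a linear map
$$\Theta:V\to W,\qquad\Theta(c)=c^{[j-n]}\quad\text{for }c\in V_j.$$
Let $a\in V_i$ and $b\in V_j$. By \eqref{components}, for every $l\in\Z$ we have
$$\Theta(a_{(l)}b)=\sum_{m'+m''=i+j-n}(a^{[m']})_{(l)}b^{[m'']}.$$
The range of this finite sum does not depend on $l$. Hence the same formula holds with $[\wp]$ in place of $(l)$, and $\Theta$ maps $O^\flat(V)$ into $O^\flat(W)$. Thus
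$$w=\Theta(v)\in O^\flat(W)\cap W_{\leq0},\qquad w_0=(v_n)^{[0]}.$$
By Proposition \ref{W}(2), the class of $w_0$ is invertible in $(R_W)_0$.

Take any $c\in W_m$. There is $c'\in W_m$ with $c-c'_{(-1)}w_0\in C_2(W)$. By Lemma \ref{flat}(1) we have $c'_{[\zeta]}w\in O^\flat(W)$. Now \eqref{lead} shows that $c\in O^\flat(W)+W_{<m}$. Since the weights lie in $\frac1d\Z$ and are bounded below, induction on $m$ gives $O^\flat(W)=W$. This contradicts Proposition \ref{nonzero}.

So $x\in Z_V$. In a component with generically nondegenerate bracket, the points satisfying the standing assumption of this section are dense. Since $Z_V$ is closed, it contains this component. If $V$ is quasi-lisse, all components are of this kind.
\end{proof}

\section{Affine vertex algebras}

\subsection{Extension of ideals}
The associated variety of an affine vertex algebra need not have a dense symplectic leaf. To treat its other components we transport ideals along a homomorphism, again by means of the true height.

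\begin{lem}\label{ideals}
Let $\phi:V\to V'$ be a homomorphism of vertex algebras of finite type. Suppose that $x'\in X_{V'}$ maps to $x\in X_V$ and that $\m_x/\m_x^2\to\m_{x'}/\m_{x'}^2$ is surjective. If an ideal $I$ of $V$ lies in $\ker\lambda_x$, then the ideal of $V'$ generated by $\phi(I)$ lies in $\ker\lambda_{x'}$.
\end{lem}

\begin{proof}
Use the true height filtration of $V'$ at $x'$. Since $C_2(V')\subseteq F^1V'$, we have $F^{1/2}V'/F^1V'=\m_{x'}/\m_{x'}^2$. So each generator $\hat u^i$ of $V'$ is congruent modulo $F^1V'$ to an element of $\phi(V)$. By Lemma \ref{height}, each monomial of true height $p$ is then congruent modulo $F^{p+1/2}V'$ to an element of $\phi(V)$. By induction,
$$V'=\phi(V)+F^pV'\quad\text{for all }p.$$

The vectors $b_{(n)}\phi(a)$, with $b\in V'$, $a\in I$ and $n\in\Z$, span a submodule of $V'$ \cite[Proposition 4.5.6]{LL}. It is $T$-stable, so it is the ideal generated by $\phi(I)$. Write $b=\phi(b')+b''$ with $b''\in F^{n+2}V'$. Then $b''_{(n)}\phi(a)\in F^1V'\subseteq\ker\lambda_{x'}$. Hence $\lambda_{x'}(b_{(n)}\phi(a))=\lambda_x(b'_{(n)}a)=0$.
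\end{proof}

\subsection{Reduction to Levi subalgebras}
Let $\g$ be a reductive Lie algebra with an invariant symmetric bilinear form $\kappa$, and let $V^\kappa(\g)$ be the universal affine vertex algebra. Its associated variety is $\g^*$. Let $\kappa_c(\g)$ be $-\frac12$ times the Killing form. We call $\kappa$ {\bf noncritical} if $\kappa-\kappa_c(\g)$ is nondegenerate. For simple $\g$ this means $k\neq-h^\vee$. For noncritical $\kappa$ the Segal-Sugawara construction makes $V^\kappa(\g)$ a vertex operator algebra, so all its ideals are graded.

Let $\g$ be semisimple and $\g=\fu_-\oplus\fl\oplus\fu$ a parabolic decomposition. Let $U$ be the unipotent group with Lie algebra $\fu$. We identify $\g^*$ with $\g$ and $\fl^*$ with $\fl$ by the Killing form of $\g$. Let $M_\fu$ be the $\beta\gamma$ system on $U$, with the fields $\gamma$ of weight $0$ and the fields $\beta$ of weight $1$.

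The Wakimoto realization of Feigin and Frenkel \cite[Theorem 6.3.1]{Fr} is a homomorphism of graded vertex algebras
\begin{equation}\label{Wak}
\phi:V^\kappa(\g)\to M_\fu\otimes V^{\kappa'}(\fl),\qquad\kappa'-\kappa_c(\fl)=(\kappa-\kappa_c(\g))|_\fl.
\end{equation}
It is obtained from the action of $\g$ on the big cell by adding terms which contain $T\gamma$, and these terms lie in $C_2$. So the induced map of associated varieties is the moment map
\begin{equation}\label{moment}
T^*U\times\fl\cong U\times(\fu_-\oplus\fl)\to\g,\qquad(g,\xi)\mapsto\Ad_g\xi.
\end{equation}

\begin{thm}\label{affine}
Let $\g$ be semisimple and $\kappa$ noncritical. Then $Z_V=X_V$ for every quotient $V=V^\kappa(\g)/I$.
\end{thm}

\begin{proof}
We use induction on $\dim\g$, the case $\g=0$ being trivial. The irreducible components of $X_V\subseteq\g$ are stable under the adjoint group. A component contained in the nilpotent cone $\NN$ is the closure of an orbit, so it lies in $Z_V$ by Theorem \ref{main}. In every other component the non-nilpotent elements are dense. Hence it suffices to show that each non-nilpotent $x\in X_V$ lies in $Z_V$.

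Let $\fl$ be the centralizer of the semisimple part of $x$. It is a proper Levi subalgebra containing $x$. Choose a parabolic decomposition with this Levi factor. The map \eqref{moment} sends $x'=(1,x)$ to $x$. Its differential at $x'$ is
$$\fu\oplus(\fu_-\oplus\fl)\to\g,\qquad(u,\xi)\mapsto[u,x]+\xi.$$
This is bijective, because $\ad x$ is invertible on $\fu$. Since $x\in X_V$, we have $I\subseteq\ker\lambda_x$. By Lemma \ref{ideals}, the ideal $I'$ generated by $\phi(I)$ lies in $\ker\lambda_{x'}$.

Write $\fl=\mathfrak z\oplus\fl'$, where $\mathfrak z$ is the center and $\fl'=[\fl,\fl]$. By \eqref{Wak}, the form $\kappa'$ is nondegenerate on $\mathfrak z$ and noncritical on $\fl'$. Thus $P=M_\fu\otimes V^{\kappa'}(\mathfrak z)$ is an irreducible Fock module for its own modes, and its endomorphisms are scalars. By the density theorem, $I'=P\otimes I''$ for an ideal $I''$ of $V^{\kappa'}(\fl')$. Put $V''=V^{\kappa'}(\fl')/I''$. We obtain a homomorphism of graded vertex algebras
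$$V\to P\otimes V'',$$
and $x'$ is a point of $X_{P\otimes V''}=X_P\times X_{V''}$ lying over $x$.

The Zhu algebra of $P\otimes V''$ is $A(P)\otimes A(V'')$ with the tensor product filtration, so $Z_{P\otimes V''}=Z_P\times Z_{V''}$. Here $A(P)$ is the tensor product of the Weyl algebra of $U$ and the symmetric algebra of $\mathfrak z$, and $\gr A(P)=R_P$ (cf. \cite{DK}). By the induction hypothesis, $Z_{V''}=X_{V''}$. Hence $x'\in Z_{P\otimes V''}$, and its image $x$ lies in $Z_V$.
\end{proof}

\subsection{Highest weight modules and $W$-algebras}
Let $\g$ be simple with a Cartan subalgebra $\h$, let $k\neq-h^\vee$, and let $V$ be a nonzero quotient of $V^k(\g)$. For an ideal $J$ of $U(\g)$, denote by $\Var(J)\subseteq\g^*$ the zero set of $\gr J$. Let $L_\g(\mu)$ be the irreducible $\g$-module of highest weight $\mu\in\h^*$. Let $\Lambda(V)$ be the set of $\mu$ such that the irreducible highest weight $\widehat\g$-module of level $k$ with top space $L_\g(\mu)$ is a $V$-module.

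\begin{cor}\label{hw}
We have
$$X_V=\Var\Big(\bigcap_{\mu\in\Lambda(V)}\Ann L_\g(\mu)\Big).$$
The algebra $V$ is quasi-lisse if and only if $\Lambda(V)$ is finite. In this case $X_V$ is the union of the varieties $\Var(\Ann L_\g(\mu))$, $\mu\in\Lambda(V)$.
\end{cor}

\begin{proof}
By \cite{FZ}, $A(V)=U(\g)/J$ for an ideal $J$, and $\mu\in\Lambda(V)$ if and only if $J\subseteq\Ann L_\g(\mu)$. Theorem \ref{affine} says that $X_V=\Var(J)$. The intersection of the primitive ideals containing $J$ has a power contained in $J$ \cite{Di}, and every primitive ideal has the form $\Ann L_\g(\mu)$ \cite{Du}. This proves the formula.

Recall that $V$ is quasi-lisse if and only if $X_V\subseteq\NN$ (cf. \cite[Lemma 6.1]{AK}). If $\Lambda(V)$ is finite, the formula shows that $X_V$ is the stated union, which lies in $\NN$. Conversely, if $\Var(J)\subseteq\NN$, then $J$ meets the center of $U(\g)$ in an ideal of finite codimension. So only finitely many central characters occur, and $\Lambda(V)$ is finite.
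\end{proof}

For $V=L_k(\g)$, the criterion for being quasi-lisse also follows from \cite{ADS}.

Finally, let $f\in\g$ be nilpotent with Slodowy slice $\mathcal S_f$, and let $H_f(V)$ be the quantum Drinfeld-Sokolov reduction of $V$. Its grading may be half-integral. As in \cite{DK,A3}, its Zhu algebra is then defined by the same formula as in Section 2, that is, it is the Ramond twisted Zhu algebra.

\begin{cor}\label{DS}
We have $Z_{H_f(V)}=X_{H_f(V)}$.
\end{cor}

\begin{proof}
By \cite{A2}, $X_{H_f(V)}=X_V\cap\mathcal S_f$. By \cite{A3}, the Zhu algebra of $H_f(V)$ is the finite Drinfeld-Sokolov reduction of $A(V)=U(\g)/J$. The variety of this reduction is $\Var(J)\cap\mathcal S_f$ by \cite{Gi}. Since $\Var(J)=X_V$ by Theorem \ref{affine}, the statement follows.
\end{proof}

\end{document}
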